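# Enumeration of Unlabeled Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count planar graphs up to isomorphism, both exactly and asymptotically. The number $g_n$ of unlabeled planar graphs on $n$ vertices is computable in time polynomial in $n$, and $g_n\sim g\,n^{-7/2}\rho^{-n}$ with $g>0$ and $27.4<\rho^{-1}<27.7$. We obtain corresponding results for connected and two-connected planar graphs, and limit laws for connectedness, isolated vertices and edges. The proofs combine edge index series, quotient maps and singularity analysis, and need no computer assistance.

*Keywords:* unlabeled planar graphs, cycle index, quotient maps, asymptotic enumeration, singularity analysis

## 1 Introduction and results

A class of graphs can be counted by cutting its members into pieces of higher connectivity and translating the cuts into equations. For unlabeled graphs these equations involve cycle index sums, and they are useful only if the symmetries of the pieces are under control. Bodirsky, Fusy, Kang and Vigerske [3] carried out this program for outerplanar graphs, whose blocks are dissected polygons. They obtained a polynomial-time counting algorithm and an asymptotic formula, and they pointed out that both were missing for planar graphs, the subject of the survey [15].

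In this paper we obtain both for planar graphs.

We first recall what is known. Labeled two-connected planar graphs were counted asymptotically by Bender, Gao and Wormald [2], and all labeled planar graphs by Giménez and Noy [12]. The labeled growth constant is $27.2268\ldots$. The unlabeled one is strictly larger [16] and at most $30.061$ [5]. Drmota, Fusy, Kang, Kraus and Rué [8] extended the asymptotic results of [3] to subcritical classes such as series-parallel graphs. Planar graphs do not form such a class.

Stufler [19] recently found the asymptotic number of unlabeled *cubic* planar graphs, using computational bounds and large deviation estimates. He announces there a solution of the asymptotic problem for all planar graphs in later work; we are not aware that it has appeared. Like his proof, our asymptotic analysis avoids classifying the symmetric three-connected graphs, but it does so by different means.

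On the exact side, the reduction to three-connected graphs is due to Robinson [18] and Walsh [22]. We use it in the form given by Gagarin, Labelle, Leroux and Walsh [11]; see also [7]. In [11] the three-connected input was obtained by exhaustive generation. Unrooted maps were counted by Liskovets [14] and Wormald [23], and three-connected maps up to orientation-preserving homeomorphism efficiently by Fusy [10]. Bodirsky, Gröpl and Kang [4] counted rooted two-connected planar graphs in polynomial time, and Kang and Sprüssel [13] described the symmetries of triangulations.

Our algorithm counts all maps with an automorphism, of either orientation, and then inverts their decomposition into three-connected pieces. For the asymptotics, we show that nontrivial automorphisms of three-connected graphs only perturb the equations analytically. Coefficientwise bounds then exclude a branch point, so the singularity is inherited from three-connected maps.

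**Contributions.** Let $b_n$, $c_n$ and $g_n$ be the numbers of unlabeled two-connected, connected and arbitrary planar graphs on $n$ vertices.

**Theorem 1.1.** *The numbers $b_n$, $c_n$, $g_n$, and the number of unlabeled three-connected planar graphs on $n$ vertices, can be computed in time polynomial in $n$.*

**Theorem 1.2.** *There are positive constants $b,c,g,\beta,\rho$ such that*
$$b_n\sim b\,n^{-7/2}\beta^{-n},\qquad c_n\sim c\,n^{-7/2}\rho^{-n},\qquad g_n\sim g\,n^{-7/2}\rho^{-n},$$
*each with relative error $O(1/n)$. Moreover, $27.4<\rho^{-1}<27.7$.*

These estimates determine several properties of a typical graph.

**Theorem 1.3.** *Choose an unlabeled planar graph on $n$ vertices uniformly at random.*

1. *The probability that it is connected tends to $c/g$, and $0.962<c/g<0.963$.*
2. *The probability that it has exactly $k$ isolated vertices tends to $(1-\rho)\rho^k$.*
3. *Its number of edges is asymptotically Gaussian, with mean $\sim\mu n$ and variance $\sim\sigma^2n$ for constants $\mu,\sigma>0$.*

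**Outline.** Section 2 collects the tools. Section 3 proves Theorem 1.1. Section 4, which does not depend on Sections 3.1 and 3.2, proves Theorem 1.2. Section 5 proves Theorem 1.3.

## 2 Preliminaries

Graphs are simple. A *map* is a connected multigraph with at least one edge, embedded in the sphere and considered up to all homeomorphisms. A map with $m$ edges has $4m$ *flags* (an edge with a chosen end and side), on which its automorphisms act freely. A map is *rooted* by choosing a flag. By Whitney's theorem, three-connected planar graphs and three-connected maps are the same objects and have the same automorphisms. We call this class $\mathcal T$.

We write $f\preceq g$ for coefficientwise inequality, and $\varphi$ for Euler's function.

### 2.1 Edge index series

The monomial $\operatorname{mon}(\alpha)$ of an automorphism $\alpha$ has a factor $s_\ell$ for each cycle of $\ell$ vertices. For each cycle of $\ell$ edges it has a factor $y_\ell$ if $\alpha^\ell$ preserves their direction, and a factor $z_\ell$ otherwise. The *edge index series* of a class $\mathcal K$ is
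$$W_{\mathcal K}=\sum_{K\in\mathcal K}\frac1{|\operatorname{Aut}K|}\sum_{\alpha\in\operatorname{Aut}K}\operatorname{mon}(\alpha).$$
Setting $s_\ell=x^\ell$ and $y_\ell=z_\ell=1$ gives the ordinary generating function. For maps, $W=W^++W^-$, where the *sign* records whether $\alpha$ preserves orientation. The operator $\psi_\ell$ multiplies all indices by $\ell$.

We use the substitution rule of Pólya and Walsh [22, 11]. Suppose that the slots (vertices, corners or edges) of a distinguished core are filled with rooted pieces. For an automorphism $\alpha$ of the core, each cycle of $\ell$ slots then contributes $\psi_\ell$ of the series of the pieces. That series is taken over the automorphisms that act on the root as $\alpha^\ell$ acts on the slot, and it is normalized by the order of the group acting trivially on the root.

### 2.2 The dissymmetry identity

If an automorphism of a finite tree preserves its bipartition, then the fixed nodes and edges form a nonempty subtree. Hence, if every member of a class carries a canonical two-colored tree,
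$$W=W_{\text{marked node}}-W_{\text{marked tree edge}}.\tag{2.1}$$
For maps, this holds for each sign separately.

### 2.3 Rooted three-connected maps

Let $F(s,y)$ count rooted three-connected maps, with $s$ marking the vertices not on the root edge and $y$ the non-root edges. Mullin and Schellenberg [17] proved that
$$F=y\left(\frac1{1+sy}+\frac1{1+y}-1-\frac{(1+u)^2(1+v)^2}{(1+u+v)^3}\right),\quad u=sy(1+v)^2,\quad v=y(1+u)^2.$$
Let $U(s,y)$ be the contribution of the identity automorphisms to $W_{\mathcal T}$, with $s=s_1$ and $y=y_1$. Then $\partial_yU=s^2F/4$. Parts (a) and (b) of the next lemma are known [2, 12].

**Lemma 2.1.**

*(a) For $y>0$, the radius of convergence $r(y)$ of $s\mapsto F(s,y)$ is given by*
$$y=\frac1{(1+u)(3u-1)},\qquad r=\frac{(1+u)(3u-1)^3}{16u},\qquad u>\tfrac13.$$
*In particular, $-3\le yr'/r<0$.*

*(b) Put $Z=\sqrt{1-s/r(y)}$. Near each point $(r(y),y)$ we have $F=F_{\rm reg}+F_{\rm sing}Z^3$ and $U=U_{\rm reg}+U_{\rm sing}Z^5$, with analytic coefficients, and $F_{\rm sing}$ does not vanish.*

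*(c) If $y\ge1$ and $0\le s\le r(y)$, then*
$$sy^2\le\tfrac1{20},\qquad s\,\partial_sF\le\tfrac1{20},\qquad F\le\tfrac1{40},\qquad y\,\partial_yF\le\tfrac3{20}.$$

*Proof.* The equation $u=sy(1+y(1+u)^2)^2$ is of the type satisfied by simply generated trees. So $u$ has a square-root singularity where the Jacobian vanishes, that is, where $(1+u)(1+v)=4uv$. This gives $v=(1+u)/(3u-1)$ and the curve in (a). Differentiation yields
$$s\,\partial_sF=y\left(\frac{u(1+u)^2(1+v)^2}{(1+u+v)^4}-\frac{sy}{(1+sy)^2}\right).$$
For fixed $y$, the first fraction is a function of $u$. Its logarithmic derivative at the singular point is $(1+v)/(2u(1+u+v))\ne0$. Thus $\partial_sF$ is finite there and has a nonzero term in $Z$. This proves the statements on $F$, and integration in $y$ gives the one on $U$.

On the curve $s=r(y)$, substitution gives
$$sy^2=\frac{3u-1}{16u(1+u)},\qquad s\,\partial_sF=\frac{16}{81}\cdot\frac{3u-1}{u}\cdot\frac1{(1+u)^3}\cdot\frac{18u+1}{(9u+1)^2},$$
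$$F=\frac{5(3u-1)}{27u(1+u)^2(9u+1)(3u+2)}.\tag{2.2}$$
If $y\ge1$, then $1/3<u<5/9$. On this interval $sy^2$ increases and stays below $27/560$. Also, $s\,\partial_sF\le\frac{16}{81}\cdot\frac65\cdot\frac{27}{64}\cdot\frac7{16}=\frac7{160}$. Finally, every monomial $s^iy^j$ of $F$ has $i\ge2$ and $j\le3i$. ∎

### 2.4 Singularity analysis

Put $X=\sqrt{1-x/\rho}$. We call $f$ *admissible* if it is analytic in $|x|<\rho$, extends analytically to all $x\neq\rho$ with $|x|=\rho$, and near $\rho$ equals a convergent series $\sum f_iX^i$ with $f_1=0$. The transfer theorem [9, Chapter VI] then gives
$$[x^n]f=\left(\frac{3f_3}{4\sqrt\pi}+O(1/n)\right)n^{-5/2}\rho^{-n}.\tag{2.3}$$
If also $f_3=0$, then $[x^n]f=\big(f_5/\Gamma(-5/2)+O(1/n)\big)n^{-7/2}\rho^{-n}$.

## 3 Exact enumeration of planar graphs

Call an edge index series *computable* if its terms with at most $m$ edges can be listed in time polynomial in $m$. All coefficients below are rational numbers of polynomial bit length.

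### 3.1 Maps with an automorphism

**Lemma 3.1 (all maps).** *The series $W^\pm_{\mathcal M}$ of the class $\mathcal M$ of all maps are computable.*

*Proof.* We use quotient maps, following Liskovets [14]. An automorphism $\alpha$ of order $k$ is conjugate to an isometry of the sphere. The quotient by $\langle\alpha\rangle$ is therefore one of the following, where cone points of order $1$ are ignored.

- (a) For sign $+$: a sphere with two cone points of order $k$.
- (b) For sign $-$ and $k=2j$: a projective plane with a cone point of order $j$.
- (c) For sign $-$ and $k=2j$ with $j$ odd: a disc, bounded by a mirror, with an interior cone point of order $j$.

The cone points lie at distinct vertices or face centers of the quotient map $Q$, or, if their order is two, at free ends of half-edges. Conversely, each such $Q$ lifts to a unique pair $(M,\langle\alpha\rangle)$.

A vertex or edge of $Q$ lifts to one cycle of $\alpha$. Its length is $k/2$ if the center of the cell is on the mirror, $1$ or $2$ if it is a cone point, and $k$ otherwise. An edge cycle has type $z$ exactly when it comes from a half-edge ending at a cone point or on the mirror. Thus $Q$ determines $\operatorname{mon}(\alpha)$. The flags of $Q$ are the orbits of flags of $M$. Comparing rooted objects shows that $Q$ contributes $\varphi(k)\operatorname{mon}(\alpha)/(k|\operatorname{Aut}Q|)$ to $W_{\mathcal M}$. It remains to count the quotients.

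Color the vertices black and the face centers white, and join them through the corners. Each edge becomes a properly colored quadrangle. In case (c), the mirror may halve a quadrangle into a triangle whose monochromatic *base* lies on the mirror. The base is black for an edge along the mirror and white for an edge across it.

Let $q$ mark quadrangles, $t_a$ triangles with a base of color $a$, $h$ bichromatic sides on the mirror, and $v_a$ vertices of color $a$ off the mirror. The number of vertices of color $a$ on the mirror is the exponent of $t_a$ plus half that of $h$.

Consider tilings with an additional root polygon having $\ell$ bichromatic sides $p_0p_1,\dots,p_{\ell-1}p_\ell$, where $p_0$ has color $a$. Let $\Sigma^a_\ell$ and $\Pi^a_\ell$ count those of the sphere and of the projective plane; here $\ell$ is even and $p_\ell=p_0$. Let $\Delta^a_\ell$ count those of the disc; here the root polygon has one more side, a base $p_\ell p_0$ on the mirror. Write $\bar a$ for the other color. Then $\Sigma^a_0=v_a$, $\Pi_0^a=0$, $\Delta_0^a=1$, and for $\ell>0$,
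$$\begin{aligned}
\Sigma^a_\ell&=q\Sigma^a_{\ell+2}+\sum_i\Sigma^{\bar a}_i\Sigma^a_{\ell-2-i},\\
\Pi^a_\ell&=q\Pi^a_{\ell+2}+\sum_i\big(\Sigma^{\bar a}_i\Pi^a_{\ell-2-i}+\Pi^{\bar a}_i\Sigma^a_{\ell-2-i}\big)+(\ell/2-1)\Sigma^a_{\ell-2},\\
\Delta^a_\ell&=q\Delta^a_{\ell+2}+\sum_i\Sigma^{\bar a}_i\Delta^a_{\ell-2-i}+h\Delta^{\bar a}_{\ell-1}+t_a\Delta^a_\ell+t_{\bar a}\Delta^a_1\Delta^{\bar a}_{\ell-1}.
\end{aligned}$$
The sums run over even $i$ with $0\le i\le\ell-2$.

These are root-edge recursions of Tutte's type (compare [1, 6]), obtained by looking behind the side $p_0p_1$. If we find a quadrangle, we absorb it into the root polygon. If we find another side of the root polygon, glued without a twist, the surface splits in two. In the projective plane there are also $\ell/2-1$ twisted gluings, and erasing the twisted edge leaves a sphere. In the disc there are three further cases:

- The side lies on the mirror, and we merge it into the base.
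- It borders a triangle whose base starts at $p_0$. We absorb the triangle and merge the two bases.
- It borders a triangle with apex $p_0$. We absorb the triangle and cut along an arc joining the two bases, which gives two discs.

By induction on the number of tiles and then on $\ell$, the recursions give all coefficients in polynomial time.

Rooted maps on the sphere and on the projective plane are counted by $\Sigma_2^\bullet-v_\bullet v_\circ$ and $\Pi_2^\bullet$. In cases (a) and (b), deleting the at most two half-edges of $Q$ leaves such a map. The number of ways to insert the half-edges into corners and to place the other cone points depends only on its numbers of vertices, edges and faces. If no edge is left, then $M$ has at most two edges and is treated directly.

In case (c), the tiled discs with a marked directed boundary edge are counted by
$$t_\bullet\Delta_2^\bullet+t_\circ\Delta_2^\circ+h(\Delta_1^\bullet+\Delta_1^\circ-2h).$$
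The cone point, if any, is an arbitrary black or white vertex off the mirror. In all cases, dividing by the number of possible roots gives the required sums of $1/|\operatorname{Aut}Q|$. ∎

The proof shows that an automorphism of order $k$ involves only variables with index in $\{1,2,k/2,k\}$. So each product in the substitutions of Section 3.2 involves at most twelve variables, and can be expanded in polynomial time.

### 3.2 Three-connected planar graphs

We now invert two tree decompositions, as was done for rotations in [10]. A *bundle* is the set of all corners between an incident vertex and face. A map is *nonseparable* if each of its bundles is a single corner. Let $\mathcal L$ be the class of these maps.

**Lemma 3.2 (nonseparable maps).** *The series $W^\pm_{\mathcal L}$ are computable.*

*Proof.* An automorphism of sign $+$ fixes all corners if it is the identity, and none otherwise. An automorphism of sign $-$ fixes exactly two of the corners and half-edges at each fixed vertex. So it fixes $2(i-j)$ corners, where $i$ and $j$ are the exponents of $s_1$ and $y_1$ in its monomial. Applying this to powers, we can read off the cycle type on corners from the monomial and the sign.

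Let $A^\epsilon-1$ be the series of rooted maps with an automorphism of sign $\epsilon$ fixing the root corner, the root vertex not being counted. It is obtained from $W^\epsilon_{\mathcal M}$ by multiplying each term by twice its number of fixed corners and dividing by $s_1$. Let $I^\epsilon$ be the part of $A^\epsilon-1$ in which the root corner is alone in its bundle. Cutting along the root bundle gives a sequence of such pieces, palindromic if $\epsilon=-$. Hence
$$A^+=\frac1{1-I^+},\qquad A^-=(1+I^-)\,\psi_2A^+,$$
and $I^\pm$ are computable.

In the quadrangulation, bundles are maximal sets of parallel edges, and two bundles cannot cross. Cutting along all bundles and closing up the holes yields the nonseparable blocks of the map. Blocks and bundles are the nodes of a tree, whose edges are the corners of the blocks. By (2.1),
$$W^\epsilon_{\mathcal M}=W^\epsilon_{\mathcal L}\{A\}+\frac{s_1}2\left(\Lambda^\epsilon-I^\epsilon A^\epsilon\right).\tag{3.1}$$
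Here $\{A\}$ multiplies each monomial by $\psi_\ell A^{\epsilon^\ell}$ for each of its cycles of $\ell$ corners. The series
$$\Lambda^+=\sum_{\ell\ge1}\frac{\varphi(\ell)}\ell\log\psi_\ell A^+,\qquad\Lambda^-=\Big(I^-+\tfrac12(I^-)^2+\tfrac12\psi_2I^+\Big)\psi_2A^+$$
account for the rotations and reflections of the necklace of pieces around a marked bundle.

Since $A^\pm$ have constant term $1$, equation (3.1) expresses the terms of $W^\epsilon_{\mathcal L}$ with $m$ edges through known series and terms with fewer edges. ∎

**Theorem 3.3 (three-connected planar graphs).** *The series $W_{\mathcal T}$ is computable.*

*Proof.* Let $\mathcal L_j$ consist of the nonseparable maps with at least $j$ edges. By Tutte's decomposition [21], a member of $\mathcal L_3$ is uniquely a tree of three-connected maps, polygons and bonds, glued along virtual edges, with no two polygons and no two bonds adjacent. Polygons have at least three edges, and bonds are their duals. Both classes have computable series.

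For a pair $W=(W^+,W^-)$, let $\nabla W$ be the family $E$ of the four series
$$E^{\epsilon,y}=4s_1^{-2}\partial_{y_1}W^\epsilon,\qquad E^{\epsilon,z}=4s_2^{-1}\partial_{z_1}W^\epsilon.$$
It counts rooted maps, without the root edge and its ends, according to the four ways in which an automorphism can act on the root edge. For any such family $E$, let $[E]$ denote the substitution $y_\ell\mapsto\psi_\ell E^{\epsilon^\ell,y}$, $z_\ell\mapsto\psi_\ell E^{\epsilon^\ell,z}$ in a series of sign $\epsilon$.

The pieces that can replace an edge are counted by $E=\nabla W_{\mathcal L_2}$. The single edge contributes $E_0=\nabla W_{\rm digon}$. The pieces whose root edge belongs to a polygon or to a bond contribute, respectively,
$$E_{\rm s}=(\nabla W_{\rm polygons})[E-E_{\rm s}],\qquad E_{\rm p}=(\nabla W_{\rm bonds})[E-E_{\rm p}].$$
These equations determine $E_{\rm s}$ and $E_{\rm p}$ by induction on the number of edges.

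Subdivide each link of Tutte's tree. A map with a marked link is a digon whose edges are replaced by two pieces other than the single edge, not both from $E_{\rm s}$ and not both from $E_{\rm p}$. Marking half of the link amounts to marking an edge of this digon. With $\Omega=(1-y_1\partial_{y_1}-z_1\partial_{z_1})W_{\rm digon}$, identity (2.1) gives, for each sign,
$$W_{\mathcal L_3}=W_{\mathcal T}[E]+W_{\rm polygons}[E-E_{\rm s}]+W_{\rm bonds}[E-E_{\rm p}]+\Omega[E-E_0]-\Omega[E_{\rm s}]-\Omega[E_{\rm p}].$$
All terms except $W_{\mathcal T}[E]$ are now known. Up to terms with more edges, $[E]$ is the identity substitution. So we can solve for $W^\pm_{\mathcal T}$, one degree at a time. ∎

### 3.3 Two-connected planar graphs

Let $w(x)$ count vertex-rooted connected planar graphs, and put $w_k=w(x^k)$. From now on, the series of a class of graphs is specialized by $y_k=z_k=1$ for all $k$, $s_1=s$, and $s_k=w_k$ for $k\ge2$. For such a series $K(s,x)$, we write
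$$K_k=K(w_k,x^k).$$
Thus $K_1$ is the ordinary generating function of the *decorated* objects, in which each counted vertex carries a rooted connected planar graph.

A *network* is a connected graph with two ordered poles that becomes two-connected and planar when the poles are joined. Here $K_2$ counts as two-connected, and poles are not counted. By Trakhtenbrot's theorem [11], a network is uniquely a nonempty parallel composition of series networks, $h$-networks, and at most one edge. An *$h$-network* is obtained from a member of $\mathcal T$ by deleting a directed edge and replacing all other edges with networks.

Let $D,S,H,N$ be the series of all networks, series networks, $h$-networks and non-series networks, taken over pole-fixing automorphisms. A bar indicates the series over pole-exchanging automorphisms. Then $P=S+H$ and $N=D-S$, likewise with bars, and
$$D=2\exp\Big(P+\sum_{k\ge2}\frac{P_k}k\Big)-1,\qquad\bar D=2\exp\Big(\bar P+\sum_{k\text{ even}}\frac{P_k}k+\sum_{k\ge3\text{ odd}}\frac{\bar P_k}k\Big)-1.\tag{3.2}$$

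Let $T(s,x,y,z)$ be $W_{\mathcal T}$ with $(s_1,y_1,z_1)=(s,y,z)$ and $(s_k,y_k,z_k)=(w_k,D_k,\bar D_k)$ for $k\ge2$. The substitution rule gives
$$\begin{aligned}S&=sDN,&H&=2s^{-2}\,\partial_yT(s,x,D,\bar D),\\ \bar S&=D_2(s+w_2\bar N),&\bar H&=2w_2^{-1}\,\partial_zT(s,x,D,\bar D).\end{aligned}\tag{3.3}$$
The equation for $\bar S$ says that the middle of a symmetric series network is a vertex or a non-series network.

We regard all series with a subscript $k\ge2$ as given functions of $x$, and $Y=(S,H,\bar S,\bar H)$ as a vector of variables. Then (3.2) expresses $D,N,\bar D,\bar N$ in terms of $(x,Y)$, and (3.3) becomes
$$Y=\Phi(s,x,Y),$$
where $\Phi$ has nonnegative coefficients. We write $Y(s,x)$ for its solution.

The analogue of $T$ for polygons, with $N$ in place of $D$, is
$$R(s,x,y,z)=\frac12\sum_{k\ge1}\frac{\varphi(k)}k\log\frac1{1-e_k}-\frac{e_1}2-\frac{e_1^2+e_2}4+\frac{e_2}{1-e_2}\cdot\frac{2sz+w_2z^2+s^2N_2}4,$$
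where $e_1=sy$ and $e_k=w_kN_k$ for $k\ge2$. Define
$$\begin{aligned}\Psi(s,x,Y)={}&T(s,x,D,\bar D)+R(s,x,N,\bar N)\\&+\frac{s^2}2\Big(D-P-\frac{S^2+S_2}2-SN-HD\Big)\\&+\frac{w_2}2\Big(\bar D-\bar P-\frac{\bar S^2+S_2}2-\bar S\bar N-\bar H\bar D\Big).\end{aligned}$$

**Lemma 3.4 (two-connected planar graphs).** *The series of two-connected planar graphs is $B(s,x)=\Psi(s,x,Y(s,x))$. Moreover, $\partial_Y\Psi=0$ at $Y=Y(s,x)$.*

*Proof.* The first claim is the dissymmetry theorem of [11]. To check it, apply (2.1) to the tree whose nodes are the three-connected components and polygons, together with the pairs of vertices that span their real or virtual edges. Marked components give $T+R$. At a marked pair we see any network, except a single series network, a single $h$-network, or exactly two series networks in parallel. Marked tree edges give $SN+HD$. The barred terms count the automorphisms that exchange the two vertices of the pair.

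At the solution, (3.3) gives $\partial_yT=s^2H/2$ and $\partial_yR=s^3N^2/(2(1-sN))=s^2S/2$. So the differential of $\Psi$ with respect to $S$ and $H$ is $s^2/2$ times
$$H\,dD+S\,dN+dD-dP-S\,dS-d(SN)-d(HD)=dD-(1+D)\,dP.$$
This vanishes by (3.2). The same calculation applies to the barred variables, since $\partial_zT=w_2\bar H/2$ and $\partial_zR=w_2\bar S/2$. ∎

### 3.4 Connected and general planar graphs

Put $V=\partial_sB$. Then $V_1$ counts rooted connected graphs whose root is uncounted and lies in exactly one block. By Lemma 3.4, $V$ is the partial derivative $\partial_s\Psi$ at the solution. The block decomposition [18, 3] gives the generating functions $C$ and $G$ of connected and of all planar graphs:
$$w=x\exp\sum_{k\ge1}\frac{V_k}k,\qquad C=w+B_1-wV_1,\qquad G=\exp\sum_{k\ge1}\frac{C(x^k)}k.\tag{3.4}$$
Differentiating the first two equations and using Lemma 3.4, we get
$$C'(x)=\frac wx+w\,\frac d{dx}\sum_{k\ge2}\frac{V_k}k+(\partial_x\Psi)(w,x,Y_1).\tag{3.5}$$

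*Proof of Theorem 1.1.* By Theorem 3.3, we can compute the terms of $W_{\mathcal T}$ with at most $3n$ edges. These include all terms with at most $n+2$ vertices.

Equation (3.4) gives $[x^j]w$ from the lower coefficients of $w$ and $Y_1$. Equation (3.3) then gives $[x^j]Y_1$, because every term of $\Phi$ contains $s$ or some $w_k$. Each step uses polynomially many operations on truncated series. We thus obtain $c_n$ and $g_n$ from (3.4).

If we use $x$ in place of $w(x)$ throughout Section 3.3, then $B_1=\sum b_nx^n$. Three-connected graphs are counted by specializing $W_{\mathcal T}$. ∎

## 4 Asymptotic enumeration of unlabeled planar graphs

Let $\rho$ be the radius of convergence of $w$. It is positive, because the number of rooted maps grows only exponentially [20].

Joining a new root to both poles turns a decorated network into a rooted connected graph, which determines the network up to reversal. Also, $\bar K_1$ counts the symmetric objects among those counted by $K_1$. Therefore
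$$S_1,\,H_1,\,\bar S_1,\,\bar H_1,\,\bar D_1\preceq D_1,\qquad[x^n]D_1\le2\,[x^{n+3}]w.\tag{4.1}$$
In particular, all these series converge for $|x|<\rho$. Put $\tau=w(\rho)$ and $\delta=D_1(\rho)$.

### 4.1 Asymptotic estimates

The first lemma is the quantitative step. It involves no information about symmetries.

**Lemma 4.1 (finite derivatives).** *We have $\delta\le43/37$ and $\rho\le\tau\le r(\delta)\le1/20$. Furthermore,*
$$\rho w'(\rho)\le1.2\,\tau\le0.06,\qquad\rho D_1'(\rho)\le0.84.$$

*Proof.* We have the coefficientwise bounds
$$\begin{gathered}S_1\preceq wD_1^2,\qquad\tfrac12F(w,D_1)\preceq H_1\preceq F(w,D_1),\qquad D_1\preceq\frac2{1-P_1}-1,\\V_1\preceq\frac{w(1+D_1)}2\preceq wD_1,\qquad w\preceq\frac x{1-V_1}.\end{gathered}\tag{4.2}$$
The lower bound on $H_1$ keeps only the identity automorphisms, and the upper bound comes from choosing an embedding of the core. The bounds on $D_1$ and $w$ replace multisets by sequences. For $V_1$, mark an edge at the root and note that $(1+D_1)/2$ counts the decorated networks with adjacent poles.

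Let $0<x<\rho$. Since $F(w,D_1)$ is finite, $w\le r(D_1)$. As $D_1\ge1$, Lemma 2.1(c) applies. It gives $w\le1/20$, $V_1\le1/20$ and $P_1\le3/40$, and hence $D_1\le43/37$.

Put $a=xw'/w$ and $d=xD_1'/D_1$. Coefficientwise inequalities may be differentiated, so
$$xP_1'\le\frac{a+2d}{20}+\frac{a+3d}{20},\qquad d\le xD_1'\le\frac{2xP_1'}{(1-P_1)^2}\le2.4\Big(\frac a{10}+\frac d4\Big).$$
Thus $d\le0.6a$, and $xV_1'\le(a+d)/20\le0.08a$. Since $x\le w$,
$$a\le w'\le\frac1{1-V_1}+\frac{xV_1'}{(1-V_1)^2}\le\frac{20}{19}+0.09a.$$
So $a\le1.2$ and $d\le0.72$. Now let $x\uparrow\rho$. ∎

Since $\rho<1$, the series with subscripts $k\ge2$, and their sums in (3.2) and (3.4), are analytic in $|x|<\sqrt\rho$.

**Lemma 4.2 (symmetric cores).** *For some $\eta>0$, the series $T(s,x,y,z)-U(s,y)$ converges at $(\tau+\eta,\rho+\eta,\delta+\eta,\delta+\eta)$.*

*Proof.* A nontrivial automorphism of a three-connected planar graph leaves at most half of the edges invariant. Indeed, a moved vertex lies on at most one invariant edge and has degree at least three. At a fixed vertex, the automorphism acts on the incident edges as a nontrivial dihedral symmetry, which fixes at most half of them.

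The number $D_k^{1/k}$ is the $\ell^k$-norm of the family $(x^{\text{size}})$ indexed by the decorated networks. Hence
$$\bar D_k^{1/k}\le D_k^{1/k}\le D_2^{1/2}\qquad(k\ge2),$$
and at $x=\rho$ we have the strict inequality $D_2^{1/2}<\delta$. Similarly, $w_k^{1/k}\le w_2^{1/2}$, which is at most $\tau$ at $x=\rho$. Fix $\lambda<\delta$ such that $D_2^{1/2}\le\lambda$ for $x$ near $\rho$.

Distribute the weight of each cycle evenly over its elements. A nontrivial automorphism of a graph with $n$ vertices and $m$ edges then has weight at most $s_*^ny_*^m$. Here $y_*=\sqrt{(\delta+\eta)\lambda}$, and $s_*\to\tau$ as $\eta\to0$. The whole sum is at most $s_*^2y_*F(s_*,y_*)$. This is finite for small $\eta$, because $r(\sqrt{\delta\lambda})>r(\delta)\ge\tau$. ∎

The vector $\xi(x)=(w(x),Y_1(x))$ satisfies the five equations $\xi=\Theta(x,\xi)$, where
$$\Theta(x,s,Y)=\Big(x\exp\Big(\partial_s\Psi+\sum_{k\ge2}\frac{V_k}k\Big),\ \Phi\Big).$$
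Consider the points $(x,\xi(x))$ with $|x|\le\rho$. The series $R$ is analytic there, since $|e_k|\le1/20$. By Lemma 4.2, the only terms of $\Phi$ and $\Psi$ that can be singular are $F(s,D)/2$ and $U(s,D)$.

As $D_1=1+2x+\cdots$, we have $|D_1(x)|<\delta$ for $x\ne\rho$. So these terms are also analytic, unless $x=\rho$ and $\tau=r(\delta)$. In that case Lemma 2.1(b) gives, locally,
$$\Theta=\Theta_{\rm reg}+\Theta_{\rm sing}Z^3,\qquad Z=\sqrt{1-s/r(D)},\tag{4.3}$$
with analytic coefficients. The $H$-component of $\Theta_{\rm sing}$ is nonzero. In either case, $\partial_\xi\Theta$ is continuous along $\xi(x)$ on the closed disc.

**Lemma 4.3 (no branch point).** *The matrix $\mathrm{Id}-\partial_\xi\Theta$ is invertible at $(x,\xi(x))$ for all $|x|\le\rho$.*

*Proof.* Let $J(x)=\partial_Y\Phi(w,x,Y_1)$. Differentiating $Y_1=\Phi(w,x,Y_1)$ gives
$$Y_1'=w'\,\partial_s\Phi+\partial_x\Phi+JY_1'.$$
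At $x=\rho$, all terms are nonnegative, and they are finite by Lemma 4.1 and (4.1). All components of $\partial_s\Phi$ are positive; for $H$ and $\bar H$, consider the core $K_4$. Thus the positive vector $Y_1'(\rho)$ satisfies $J(\rho)Y_1'(\rho)<Y_1'(\rho)$, and $J(\rho)$ has spectral radius less than $1$. By positivity of the coefficients, the same bound holds for $J(x)$, uniformly in $|x|\le\rho$.

Likewise, for $0<x<\rho$, (3.4) gives $w'\ge w/x+ww'\,\partial_sV(w,x)$. By Lemma 4.1, $w\,\partial_sV(w,x)\le1/6$. By positivity, this bounds the modulus for all $|x|<\rho$.

Finally, $V=\partial_s\Psi(s,x,Y(s,x))$ and $\partial_sY=(\mathrm{Id}-J)^{-1}\partial_s\Phi$. Taking a Schur complement gives
$$\det(\mathrm{Id}-\partial_\xi\Theta)=\det(\mathrm{Id}-J)\,\big(1-w\,\partial_sV(w,x)\big)\qquad(|x|<\rho).$$
This is bounded away from zero, and the claim follows by continuity. ∎

**Theorem 4.4 (rooted connected planar graphs).** *We have $\tau=r(\delta)$. The components of $\xi(x)$ are admissible, and $[x^n]w\sim\hat c\,n^{-5/2}\rho^{-n}$ with $\hat c>0$.*

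*Proof.* By Lemma 4.3 and the implicit function theorem, $\xi$ extends analytically to each $x\ne\rho$ with $|x|=\rho$. If $\tau<r(\delta)$, it would also extend to $\rho$, contrary to Pringsheim's theorem. So $\tau=r(\delta)$, and (4.3) applies.

Treat $\zeta=Z^3$ as an independent variable. By Lemma 4.3, the system $\xi=\Theta_{\rm reg}+\zeta\Theta_{\rm sing}$ has a unique analytic solution $\xi^*(x,\zeta)$ near $(\rho,0)$ with $\xi^*(\rho,0)=\xi(\rho)$. At that point,
$$\partial_\zeta\xi^*=(\mathrm{Id}-\partial_\xi\Theta_{\rm reg})^{-1}\Theta_{\rm sing}\ne0.$$
For real $x\uparrow\rho$ we have $\xi(x)=\xi^*(x,Z^3)$, where
$$Z^2=1-\frac{w(x)}{r(D_1(x))}\sim\kappa\,(1-x/\rho).$$
Here $0<\kappa<\infty$, by Lemma 4.1 and because $r'<0$.

Substituting $\xi^*(x,Z^3)$ into $Z^2=1-s/r(D)$ therefore gives an analytic equation of the form
$$Z^2=\kappa(1-x/\rho)+O(|x-\rho|^2+|Z|^3).$$
Solving for $x$ gives $X^2=Z^2/\kappa+O(Z^3)$, analytic in $Z$. Hence $Z=\sqrt\kappa\,X+O(X^2)$ is analytic in $X$, and
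$$\xi(x)=\xi^*(x,0)+\kappa^{3/2}\,\partial_\zeta\xi^*(\rho,0)\,X^3+O(X^4).$$
So all five components are admissible. By (2.3), at least one has coefficients of exact order $n^{-5/2}\rho^{-n}$. By (4.1), so does $w$. ∎

**Theorem 4.5 (unrooted planar graphs).** *The three estimates of Theorem 1.2 hold, and $g=G(\rho)\,c$.*

*Proof.* Near $(\rho,\xi(\rho))$, the function $\partial_x\Psi$ has the form (4.3). It is analytic at the other points $(x,\xi(x))$ of the closed disc. Thus $C'$ is admissible by (3.5), and
$$nc_n=(c+O(1/n))\,n^{-5/2}\rho^{-n}$$
for some constant $c$. As in [3], the inequality $nc_n\ge[x^n]w$ shows that $c>0$.

The first odd power in the expansion of $C$ is therefore $X^5$. By (3.4), $G$ is the product of $e^C$ and a function analytic in $|x|<\sqrt\rho$. So its first odd power is also $X^5$, with the coefficient multiplied by $G(\rho)$. This gives the estimate for $g_n$.

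For two-connected graphs, use $x$ in place of $w(x)$, and let $\beta>0$ be the radius of convergence of the resulting series $D_1$. Drop the first component of $\Theta$ and all statements about $V$. The proof of Lemma 4.1 applies with $a=1$, Lemma 4.2 is unchanged, and Lemma 4.3 reduces to its statement about $J$.

The proof of Theorem 4.4, with Pringsheim's theorem applied to $D_1$, shows that $Y_1$ is admissible at $\beta$ and that $[x^n]D_1$ has exact order $n^{-5/2}\beta^{-n}$. By Lemma 3.4, $B_1'=\partial_s\Psi+\partial_x\Psi$ is admissible. Thus $nb_n=(b+O(1/n))n^{-5/2}\beta^{-n}$.

Every network arises from a two-connected planar graph by marking a directed edge and keeping or deleting it. So $[x^n]D_1\le12(n+2)b_{n+2}$, and $b>0$. ∎

### 4.2 Numerical approximation of the growth constant

We complete the proof of Theorem 1.2. Since $\tau=r(\delta)$, the point $(\tau,\delta)$ corresponds to a parameter $u\in(1/3,5/9)$ in Lemma 2.1. Then $\delta$ decreases and $\tau$ increases with $u$. By (3.3) and (2.2),
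$$p:=S_1(\rho)=\frac{\tau\delta^2}{1+\tau\delta}=\frac{3u-1}{(1+u)^2(9u+1)},\qquad f:=F(\tau,\delta)=\frac{5p}{27u(3u+2)}.$$
On this interval the logarithmic derivative of $p$ is at least $3/4$, while those of $1+f/p$ and $1+f/(2p)$ are at least $-5/8$. So $p+f$ and $p+f/2$ increase with $u$.

By (4.2),
$$\frac{\delta-1}{\delta+1}\le p+f.$$
At $u=0.53105$ the two sides are $0.04813\ldots$ and $0.04803\ldots$. Hence $u>0.53105$, which gives $\tau>0.0376$ and $\delta<1.102$. Again by (4.2),
$$\rho\ge\tau\Big(1-\frac{\tau(1+\delta)}2\Big)>0.0376\,(1-1.051\cdot0.0376)>0.03611>\frac1{27.7}.$$
In particular, $\rho^2>0.0013$.

For the other direction, the reflection of the core $K_4$ that fixes both poles gives $H_1(\rho)\ge f/2+\rho^2/2$. Also, $P_2(\rho)\ge\rho^2$. So (3.2) yields
$$\log\frac{1+\delta}2\ge p+\frac f2+0.0013.$$
At $u=0.53175$ the two sides are $0.04724\ldots$ and $0.04727\ldots$. Hence $u<0.53175$, which gives $\tau<0.03798$.

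The edge and the triangle, as blocks, give $V_1(\rho)\ge\tau+(\tau^2+\rho^2)/2$ and $V_2(\rho)\ge\rho^2$. By (3.4),
$$\rho\le\tau\exp\big(-\tau-\tau^2/2-0.0013\big)<0.03798\,e^{-0.04}<\frac1{27.4}.\qquad∎$$

Further digits can be certified. Truncate $w$ and $D_1$ at degree $n$, and let $\rho_n$ be the positive root of the truncated equation $w=r(D_1)$. By Lemma 4.1, the omitted tails at $\rho$ are at most $0.06/n$ and $0.84/n$. Moreover, $|r'|\le3/20$ on $[1,\infty)$, and the truncated function $w-r(D_1)$ has derivative at least $1$. Hence $0\le\rho_n-\rho\le1/(5n)$.

## 5 Random unlabeled planar graphs

### 5.1 Connectedness and isolated vertices

*Proof of Theorem 1.3 (1) and (2).* By Theorem 4.5, $c_n/g_n\to1/G(\rho)$. From $G\preceq1/(1-C)$, $C\preceq w$ and $G=\prod_n(1-x^n)^{-c_n}$, we obtain
$$0.962<1-\tau\le\frac1{G(\rho)}\le(1-\rho)(1-\rho^2)<0.963.$$
The graphs with at least $k$ isolated vertices number $g_{n-k}$, and $g_{n-k}/g_n\to\rho^k$. ∎

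### 5.2 Number of edges

*Proof of Theorem 1.3 (3).* Let $t$ mark edges. In Sections 3.3 and 3.4, the factor $2$ in (3.2) becomes $1+t$, and $K_k$ becomes $K(w(x^k,t^k),x^k,t^k)$. Lemma 3.4 is unaffected.

An object with $n$ counted vertices has at most $3n+1$ edges. So the series with subscripts $k\ge2$ remain analytic for $|x|\le\rho$ and $t$ near $1$, and the strict inequalities in the proof of Lemma 4.2 persist. Thus $\Theta$ depends analytically on $t$.

The expansions in Theorems 4.4 and 4.5 come from the implicit function theorem at points of the compact disc $|x|\le\rho$. They therefore extend to $t$ in a complex neighborhood of $1$. Uniformly in that neighborhood,
$$[x^n]G(x,t)=g(t)\,n^{-7/2}\rho(t)^{-n}(1+O(1/n)),$$
with $g(t)$ and $\rho(t)$ analytic, and likewise for $C(x,t)$ with the same $\rho(t)$.

By the quasi-powers theorem [9, Section IX.5], the number of edges has mean $\mu n+O(1)$ and variance $\sigma^2n+O(1)$, with the same constants for connected and for general graphs. It is asymptotically Gaussian if $\sigma>0$. Clearly $\mu\ge1$. It remains to show that the variance for connected graphs grows linearly.

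Call two adjacent vertices a *tail* if they form a component after the deletion of a single vertex. A tail is attached as a path or as a triangle. For $n\ge5$, tails are disjoint from each other and from all attachment vertices. So switching a tail between its two forms changes the number of edges by one and preserves the set of tails.

Condition on the graph obtained by turning all tails into paths, and suppose that it has $j$ tails. The random graph is then a uniform orbit of two-colorings of the tails. By Burnside's lemma, such an orbit is obtained from a uniform pair consisting of an automorphism and a coloring that it fixes. Given the automorphism, its cycles are colored independently. So the conditional variance is at least $j/4$.

Attaching a path tail at the root of a rooted graph shows that $\mathbb E[j]\ge[x^{n-2}]w/c_n$. This is of order $n$ by Theorems 4.4 and 4.5. Hence $\sigma>0$. ∎

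## 6 Conclusion

The table compares our results with those of [12] for labeled planar graphs, whose number is divided by $n!$.

| | labeled | unlabeled |
|---|---|---|
| subexponential factor | $n^{-7/2}$ | $n^{-7/2}$ |
| growth constant | $27.2268\ldots$ | between $27.4$ and $27.7$ |
| probability of connectedness | $0.9632\ldots$ | between $0.962$ and $0.963$ |
| isolated vertices | Poisson | geometric |
| number of edges | Gaussian | Gaussian |

We have not implemented the algorithm of Section 3 or optimized its running time, and we give no numerical values for $b,c,g,\beta,\mu,\sigma$.

## References

1. E. A. Bender, E. R. Canfield, The asymptotic number of rooted maps on a surface, *J. Combin. Theory Ser. A* 43 (1986).
2. E. A. Bender, Z. Gao, N. C. Wormald, The number of labeled 2-connected planar graphs, *Electron. J. Combin.* 9 (2002), R43.
3. M. Bodirsky, É. Fusy, M. Kang, S. Vigerske, Enumeration of unlabeled outerplanar graphs, arXiv:math/0511422.
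4. M. Bodirsky, C. Gröpl, M. Kang, Sampling unlabeled biconnected planar graphs, *Proc. ISAAC 2005*.
5. N. Bonichon, C. Gavoille, N. Hanusse, D. Poulalhon, G. Schaeffer, Planar graphs, via well-orderly maps and trees, *Graphs Combin.* 22 (2006).
6. T. Budd, The peeling process of infinite Boltzmann planar maps, *Electron. J. Combin.* 23 (2016).
7. G. Chapuy, É. Fusy, M. Kang, B. Shoilekova, A complete grammar for decomposing a family of graphs into 3-connected components, *Electron. J. Combin.* 15 (2008), R148.
8. M. Drmota, É. Fusy, M. Kang, V. Kraus, J. Rué, Asymptotic study of subcritical graph classes, *SIAM J. Discrete Math.* 25 (2011).
9. P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.
10. É. Fusy, Counting unrooted maps using tree-decomposition, *Sém. Lothar. Combin.* 54A (2007).
11. A. Gagarin, G. Labelle, P. Leroux, T. Walsh, Two-connected graphs with prescribed three-connected components, arXiv:0712.1869.
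12. O. Giménez, M. Noy, Asymptotic enumeration and limit laws of planar graphs, *J. Amer. Math. Soc.* 22 (2009).
13. M. Kang, P. Sprüssel, Characterisation of symmetries of unlabelled triangulations and its applications, arXiv:1509.00581.
14. V. A. Liskovets, A census of non-isomorphic planar maps, in *Algebraic Methods in Graph Theory*, 1981.
15. V. A. Liskovets, T. R. Walsh, Ten steps to counting planar graphs, *Congr. Numer.* 60 (1987).
16. C. McDiarmid, A. Steger, D. J. A. Welsh, Random planar graphs, *J. Combin. Theory Ser. B* 93 (2005).
17. R. C. Mullin, P. J. Schellenberg, The enumeration of c-nets via quadrangulations, *J. Combin. Theory* 4 (1968).
18. R. W. Robinson, Enumeration of non-separable graphs, *J. Combin. Theory* 9 (1970).
19. B. Stufler, Asymptotic enumeration of unlabelled cubic planar graphs, arXiv:2606.17992.
20. W. T. Tutte, A census of planar maps, *Canad. J. Math.* 15 (1963).
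21. W. T. Tutte, *Connectivity in Graphs*, University of Toronto Press, 1966.
22. T. R. S. Walsh, Counting unlabelled three-connected and homeomorphically irreducible two-connected graphs, *J. Combin. Theory Ser. B* 32 (1982).
23. N. C. Wormald, Counting unrooted planar maps, *Discrete Math.* 36 (1981).
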